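\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\iu{\mathrm{i}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ol{\overline}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}

\title{Growth of Sobolev norms for the cubic Klein--Gordon equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cubic Klein--Gordon equation on the torus of dimension $d\ge3$.
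For every $s>1$ we construct smooth real solutions whose $H^s\times H^{s-1}$
norm is arbitrarily small initially and arbitrarily large at a later time.
This holds for unit mass, for every positive mass whose square is a sum of $d$
rational squares, and for a residual set of masses. It is the Klein--Gordon
counterpart of the theorem of Colliander, Keel, Staffilani, Takaoka and Tao for
the Schr\"odinger equation. The solutions are close to superpositions of
polarized waves which, in co-moving coordinates, satisfy the dispersion
relation exactly with one common frequency. For suitable wave numbers, the
envelope equations reduce to a finite difference scheme for a transport
equation of Burgers type, and a rarefaction wave carries energy to high
frequencies.
\end{abstract}

\section{Introduction}

\subsection{Problem formulation}
We are concerned with the transfer of energy to high frequencies in nonlinear
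wave equations on compact domains. Our object is the cubic Klein--Gordon
equation
\begin{equation}\label{eq:KG}
\partial_t^2u-\Delta u+\mu^2u+\lambda u^3=0,\qquad
x\in\T^d=(\R/2\pi\Z)^d,\quad d\ge3,
\end{equation}
for a real-valued function $u=u(t,x)$. The mass $\mu>0$ and the real
coefficient $\lambda\ne0$ are fixed. Solutions are measured by
\[
\|u(t)\|_s^2=\|u(t,\cdot)\|_{H^s}^2+\|\partial_tu(t,\cdot)\|_{H^{s-1}}^2,
\qquad
\|f\|_{H^s}^2=\sum_{k\in\Z^d}(1+|k|^2)^s|\wh f(k)|^2 .
\]
In the model case $d=3$, $\mu=\lambda=1$, smooth solutions are global, and by
energy conservation $\|u(t)\|_1$ stays small for all times if it is small
initially.

The question is whether this stability breaks down for $s>1$: given
$\delta,K>0$, is there a solution with $\|u(0)\|_s<\delta$ and
$\|u(t_*)\|_s>K$ at some time $t_*$? We show that there is one, for every
$s>1$, in the model case and for a dense set of further masses.

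\subsection{Related literature}
The growth of Sobolev norms in Hamiltonian partial differential equations was
put forward as a problem by Bourgain \cite{Bou96,Bou00}. For the cubic
Schr\"odinger equation on $\T^2$, the above question was answered by
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Their construction
has been supplied with time estimates \cite{GK} and carried over to other
nonlinearities \cite{GHP} and to irrational tori \cite{GG}. Growth by other
mechanisms is known for the half-wave equation \cite{GeGr} and has recently been
studied for water waves with vorticity \cite{LMMT}.

For second-order wave equations, most results point in the opposite direction.
For almost every mass, small smooth solutions exist and remain small over very
long times; see \cite{Bam,CHL} in one dimension and \cite{Del,BFG,BG} in higher
dimensions. The closest results on energy transfer are of two kinds.
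(i) Growth of Sobolev norms was obtained for one-dimensional wave equations
whose linear part is modified for the purpose \cite{Bou96,Giu}.
(ii) For the cubic wave equation on $\T^2$, Giuliani, Guardia, Martin and
Pasquali \cite{GGMP} constructed chaotic exchanges of energy among resonant
modes, which do not give arbitrarily large growth in a fixed Sobolev norm. To
our knowledge, the question was open for \eqref{eq:KG}.

\subsection{Polarized waves in co-moving coordinates}
We start from an idea of Shi and Lubich \cite{SL}, who compute highly
oscillatory Klein--Gordon wave packets. They separate the two branches of the
dispersion relation, follow each polarized wave in co-moving coordinates, and
use exponential weights for which the large terms cancel exactly. Errors are
then bounded in the Wiener algebra, whose norm is unaffected by the weights.

A narrow wave packet cannot change its Sobolev norm appreciably. We therefore
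let the frame move with the limiting group velocity $1$. In this frame the single
weight $\e^{-\iu\mu t}$ gives exact cancellation for a two-parameter family of
wave vectors of widely different lengths. For linear equations this is the
light-front correspondence with the Schr\"odinger equation known in physics
\cite{Sus}. Resonant quadruples in the family are rectangles in a plane, as in
\cite{CKSTT}, from which we also take the use of generic rational
configurations and their dilation to integer ones.

The dynamical mechanism of \cite{CKSTT} does not carry over. In \eqref{eq:KG}
the nonlinearity shifts each frequency by an amount that depends on the
frequency, and this detunes the rectangles. We use chains of rectangles that
have one vertex in common. A strong standing wave of low frequency, which is
negligible in $H^s$, halves the shift of the common mode. The rectangles can
then be tuned so that they remain resonant while energy is exchanged. The
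remaining self-interaction is suppressed by spreading the energy over many
chains. Drift along resonances that stay tuned goes back to Nekhoroshev
\cite{Nek} and is used in \cite{Giu}. Chains of orthogonal steps appear in
\cite{Cha} for a linear Schr\"odinger equation with a prescribed potential.

\subsection{Outline}
Section~\ref{sec:prep} derives the envelope equations and shows that they
describe solutions of \eqref{eq:KG}. Section~\ref{sec:chains} constructs the
wave numbers, a limit system for the envelopes, and the associated difference
scheme. The main results are stated in Section~\ref{sec:main}. Their proofs
occupy Section~\ref{sec:cons}, where two defects are estimated, and
Section~\ref{sec:stab}, where the errors are bounded in terms of the defects.

\subsection{Extensions and limitations}
Real solutions of \eqref{eq:KG} also solve the complex equation with
nonlinearity $\lambda|u|^2u$, so the results apply to that equation as well.
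We do not treat $d\le2$ or $\mu=0$, and we make no assertion for
Lebesgue-almost every mass. We give no bound for $t_*$. As in \cite{CKSTT}, the
solution depends on $K$; we do not construct a single unbounded orbit.

\section{Preparation: Co-moving coordinates, polarized waves, and envelope
equations}\label{sec:prep}

In this section we assume that
\begin{equation}\label{eq:mass}
\mu=|f_0|\quad\text{for some } f_0\in\Q^d\setminus\{0\}.
\end{equation}
We use the following standard facts. Smooth data give a unique smooth local
solution of \eqref{eq:KG}, which continues as long as its maximum norm stays
bounded. On a compact interval of existence it persists under small changes of
$\mu$ and depends continuously on $\mu$ in every Sobolev norm.

\subsection{Reformulation in co-moving coordinates}
Since $d\ge3$, there are nonzero $f_1,f_2\in\Z^d$ such that $f_0,f_1,f_2$ are
mutually orthogonal. Replacing $f_1$ by $|f_2|^2f_1$, we can assume that
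$\rho=|f_1|^2/|f_2|^2$ is an integer. On $\R^2$ we define
\[
\langle n,n'\rangle=\rho\,n_1n_1'+n_2n_2',\qquad w(n)=\langle n,n\rangle .
\]
Orthogonality and rectangles in $\R^2$ always refer to this inner product,
while $n\cdot y=n_1y_1+n_2y_2$. In the model case one can take the coordinate
vectors for $f_0,f_1,f_2$, and then $\rho=1$.

Let $R$ be a positive integer and $N=R^2|f_2|^2/(2\mu)$. As $\mu^2$ is
rational, we have $Nf_0/\mu\in\Z^d$ for all multiples $R$ of a fixed integer.
Only such $R$ are considered. With $0<\eps\le1$ we set
\begin{equation}\label{eq:coord}
u(t,x)=\eps\,U(t,y,\xi),\qquad y=(Rf_1\cdot x,\ Rf_2\cdot x),\qquad
\xi=N\Bigl(\frac{f_0\cdot x}{\mu}-t\Bigr),
\end{equation}
where $U$ is $2\pi$-periodic in $y_1,y_2,\xi$. Then $u$ is a function on $\T^d$,
and it solves \eqref{eq:KG} if
\begin{equation}\label{eq:U}
\mathcal LU+\lambda\eps^2U^3=0,\qquad
\mathcal L=\partial_t^2-2N\partial_t\partial_\xi
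-2\mu N(\rho\,\partial_{y_1}^2+\partial_{y_2}^2)+\mu^2 .
\end{equation}
The terms of order $N^2$ have cancelled. Distinct Fourier modes
$\e^{\iu(n\cdot y+j\xi)}$ of $U$ correspond to distinct wave vectors
$k\in\Z^d$ of $u$, and
\begin{equation}\label{eq:k}
|k|^2=N^2j^2+2\mu N\,w(n).
\end{equation}
For a function $f(t)$ and an integer $l$ we have
\begin{equation}\label{eq:symbol}
\begin{aligned}
\mathcal L\bigl(f\,\e^{\iu(n\cdot y+j\xi-l\mu t)}\bigr)
&=\bigl(f''-2\iu(Nj+l\mu)f'+D_{njl}f\bigr)\,\e^{\iu(n\cdot y+j\xi-l\mu t)},\\
D_{njl}&=2\mu N\bigl(w(n)-lj\bigr)+\mu^2(1-l^2).
\end{aligned}
\end{equation}
Hence all polarized waves $\e^{\iu(n\cdot y+w(n)\xi-\mu t)}$, $n\in\Z^2$,
solve the linear equation exactly. By \eqref{eq:k}, their wave vectors have
length $Nw(n)+\cO(1)$.

\subsection{Envelope equations}
A \emph{right angle} of a set $S\subset\R^2$ is a triple $(A,B,C)$ of distinct
points of $S$ with $\langle A-B,C-B\rangle=0$. A finite set
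$\Lambda\subset\Z^2$ is called \emph{admissible} if $w(n)$ is odd for all
$n\in\Lambda$ and if $A-B+C\in\Lambda$ for every right angle $(A,B,C)$ of
$\Lambda$. The envelope equations on an admissible set are
\begin{equation}\label{eq:env}
\iu\,w(n)\frac{\d z_n}{\d\tau}=(2M-|z_n|^2)z_n+2\sum z_A\ol{z_B}z_C,
\qquad M=\sum_{n'\in\Lambda}|z_{n'}|^2,\qquad n\in\Lambda .
\end{equation}
The first sum has one term for each rectangle in $\Lambda$ with vertex $n$,
whose diagonals are denoted by $\{A,C\}$ and $\{B,n\}$. Solutions conserve
$\sum w(n)|z_n|^2$ and are therefore global.

\begin{proposition}[Dominant terms of the solution]\label{prop:approx}
Let $\Lambda$ be admissible, let $z$ solve \eqref{eq:env}, and let $\tau_*>0$.
Put
\[
V=\sum_{n\in\Lambda}z_n(\tau)\,\e^{\iu(n\cdot y+w(n)\xi-\mu t)}
+\text{complex conjugate},\qquad \tau=\frac{3\lambda\eps^2}{2N}\,t .
\]
If $\eps$ and $1/N$ are sufficiently small, then \eqref{eq:U} has a smooth real
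solution $U$, defined for all $t\ge0$ with $|\tau|\le\tau_*$, such that
\[
\|U(t,\cdot)-V(t,\cdot)\|_{L^\infty}\le C(\eps^2+N^{-1}).
\]
At $t=0$, the functions $U-V$ and $\partial_t(U-V)$ are trigonometric
polynomials of degree at most $C$ with coefficients bounded by $C\eps^2$. The
constant $C$ is independent of $\eps$ and $N$.
\end{proposition}

The proof follows the scheme of \cite[Section~2.1]{SL}, which has precursors in
\cite{KSM,CL}. It uses the Wiener algebra $\cA$ of functions on $\T^3$, with norm
$\|f\|_\cA=\sum_{n,j}|\wh f(n,j)|$. We recall that
$\|fg\|_\cA\le\|f\|_\cA\|g\|_\cA$ and $\|f\|_{L^\infty}\le\|f\|_\cA$.

\begin{proof}
(a) \emph{Resonant terms.} We expand
\[
V^3=\sum_{n,j,l}g_{njl}(\tau)\,\e^{\iu(n\cdot y+j\xi-l\mu t)}.
\]
This is a finite sum, independent of $\eps$ and $N$, with $j$ odd and
$l\in\{\pm1,\pm3\}$. The terms with $l<0$ are the conjugates of those with
$l>0$. For $l=3$ we have $n=A+B+C$ and $j=w(A)+w(B)+w(C)$ with
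$A,B,C\in\Lambda$. Then $w(n)\le3j$, and so $D_{nj3}\le-8\mu^2$. For $l=1$ the
terms are $3z_A\ol{z_B}z_C$ with $n=A-B+C$ and $j=w(A)-w(B)+w(C)$, and
\[
w(n)-j=2\langle A-B,C-B\rangle\in\Z .
\]
Thus $|D_{nj1}|\ge2\mu N$, unless $A=B$, or $C=B$, or $(A,B,C)$ is a right
angle. In these three cases $D_{nj1}=0$ and $n\in\Lambda$. Summing over them
shows that $g_{n,w(n),1}$ is three times the right-hand side of \eqref{eq:env}.

(b) \emph{Defect bound.} We define the real function
\[
\wt U=V-\lambda\eps^2\sum_{D_{njl}\ne0}\frac{g_{njl}(\tau)}{D_{njl}}\,
\e^{\iu(n\cdot y+j\xi-l\mu t)}
\]
and its defect $\cR=\mathcal L\wt U+\lambda\eps^2\wt U^3$. For $N\ge4\mu$ the
denominators have modulus at least $8\mu^2$. Each $t$-derivative of a
coefficient gives a factor $\cO(\eps^2/N)$. We now use \eqref{eq:symbol}. The
terms $-2\iu Njf'$ coming from $V$ cancel the resonant part of
$\lambda\eps^2V^3$, by \eqref{eq:env}. The terms $D_{njl}f$ coming from
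$\wt U-V$ cancel its non-resonant part. The remaining terms from $V$ are
$\cO(\eps^2/N)$. The remaining terms from $\wt U-V$ are $\cO(\eps^4)$, and so is
$\eps^2(\wt U^3-V^3)$. Therefore
\[
\|\cR(t,\cdot)\|_\cA\le C\eps^2(\eps^2+N^{-1}),\qquad|\tau|\le\tau_* .
\]

(c) \emph{Error bound.} Let $U$ solve \eqref{eq:U} with the Cauchy data of
$\wt U$. By uniqueness, $U(t,y,\xi+\pi)=-U(t,y,\xi)$, so only odd $j$ occur in
$U$. The error $\mathcal E=U-\wt U$ has zero Cauchy data and satisfies
$\mathcal L\mathcal E=f$ with $f=-\lambda\eps^2(U^3-\wt U^3)-\cR$. This gives
\[
\wh{\mathcal E}(t,n,j)=\int_0^t\e^{\iu Nj(t-t')}\,
\frac{\sin(\Omega_{nj}(t-t'))}{\Omega_{nj}}\,\wh f(t',n,j)\,\d t',
\qquad\Omega_{nj}^2=\mu^2+2\mu Nw(n)+N^2j^2 .
\]
Since $j$ is odd, $\Omega_{nj}\ge N$. As long as $\|\mathcal E\|_\cA\le1$, we
obtain
\[
\|\mathcal E(t,\cdot)\|_\cA\le\frac{C\eps^2}{N}\int_0^t
\bigl(\|\mathcal E(t',\cdot)\|_\cA+\eps^2+N^{-1}\bigr)\,\d t' .
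\]
The quantity $\eps^2t/N$ is bounded, and Gronwall's inequality yields
$\|\mathcal E\|_\cA\le C(\eps^2+N^{-1})$. For small $\eps$ and $1/N$ this is
less than $1$. Hence the solution exists and satisfies this bound on the whole
interval.
\end{proof}

\section{Chains of resonant rectangles}\label{sec:chains}

\subsection{Construction of the wave numbers}
We write $n^*=(n_1,-n_2)$ for the mirror image of $n$. In the following lemma,
$r$ and $r^*$ carry the standing wave and $q$ is the common vertex. Energy will
be supplied by the modes $p_{\alpha j}$ and will travel along the modes
$k_{\alpha j}$. We use the relative weights
\[
W(n)=w(n)/w(q).
\]

\begin{lemma}[Admissible sets]\label{lem:set}
Let $\nu,J\ge1$ be integers, let $L,v_0,\dots,v_{J-1}>1$ be real numbers, and
let $\zeta>0$. There is an admissible set $\Lambda$ that consists of points
\[
r,\quad q,\quad k_{\alpha j}\ (0\le j\le J),\quad p_{\alpha j}\ (0\le j<J),
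\qquad\alpha=1,\dots,\nu,
\]
and their mirror images, all distinct, and has the following properties.
\begin{enumerate}
\item[(i)] The rectangles in $\Lambda$ are exactly the one with diagonals
$\{q,r^*\}$, $\{q^*,r\}$, those with diagonals
$\{k_{\alpha j},p_{\alpha j}\}$, $\{k_{\alpha,j+1},q\}$, and the mirror images
of the latter. In particular,
\begin{equation}\label{eq:pyth}
W(k_{\alpha,j+1})=W(k_{\alpha j})+W(p_{\alpha j})-1 .
\end{equation}
\item[(ii)] $W(r)<\zeta$, $\ |W(k_{\alpha0})-L|<\zeta\ $ and
$\ |W(p_{\alpha j})-v_j|<\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Q_e$ be the additive group of fractions with even numerator and odd
denominator. It is dense in $\R$. We construct the points in
$\Q_e\times(1+\Q_e)$. Multiplication by a common odd denominator then gives
integer points with odd $w(n)$, and changes neither right angles nor $W$.

We begin with $r=(0,y)$, $q=(2,y)$ and their mirror images, where $y\in1+\Q_e$
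is so small that $W(r)<\zeta$. This set $S$ is enlarged step by step. At each
stage $S^*=S$, and every right angle of $S$ is a corner of one of the
rectangles in (i) constructed so far. A point $k\in S\setminus\{q\}$ is called
\emph{free} if, with $D=k-q$,
\begin{itemize}
\item[--] $\{k,q\}$ is the only pair of distinct points of $S$ whose difference
is parallel to $D$, and
\item[--] $\langle D,D^*\rangle\ne0$.
\end{itemize}
In that case the segment from $q$ to $k$ is not a side of a rectangle in $S$,
and $D$ is not parallel to a coordinate axis.

(a) \emph{A common observation.} Let $E\in\Z^2$ have two nonzero components and
satisfy $\langle E,E^*\rangle\ne0$. We will adjoin one or two points $Z+tE$, with
$Z\in S$ and $t\in\Q_e$, and their mirror images. Each point of the enlarged
set is then of the form $Z_0+tZ_1$ with $Z_0\in S$ and $Z_1\in\{0,E,E^*\}$.
Coincidence of points, and orthogonality or parallelism of differences, are
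polynomial equations in $t$. We discard the finitely many $t$ that solve one of
these equations without its being an identity. Since $W(q+tE)$ takes every value
greater than $1$ for real $t$, we can still choose $t$ so that $W(q+tE)$ is
within $\zeta$ of any prescribed number greater than $1$.

Let $(A,B,C)$ be a right angle of the enlarged set. The coefficient of $t^2$
gives $\langle A_1-B_1,C_1-B_1\rangle=0$. The isosceles triangle $0,E,E^*$ has
no right angle. After exchanging $A$ and $C$ if necessary, we therefore have
$A_1=B_1$, and hence $A_0\ne B_0$. The other two coefficients give
\begin{equation}\label{eq:coef}
\langle A_0-B_0,C_1-B_1\rangle=0,\qquad\langle A_0-B_0,C_0-B_0\rangle=0 .
\end{equation}
We also note that neither $E^*$ nor $E-E^*$ is parallel to $E$.

(b) \emph{Starting a chain.} Choose $E$ as in (a), neither parallel nor
orthogonal to any nonzero difference of points of $S$. Then $E^*$ has the same
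property. Adjoin $k_{\alpha0}=q+tE$ and its mirror image, with
$|W(k_{\alpha0})-L|<\zeta$. For a right angle as in (a) we must have
$A_1=B_1=0$, and \eqref{eq:coef} gives $C_1=0$. So there is no new right angle.
If $A\ne B$ and $A-B$ is parallel to $E$ identically in $t$, then $A_0=B_0$ and
$\{A_1,B_1\}=\{0,E\}$. Hence $k_{\alpha0}$ is free.

(c) \emph{Extending a chain.} Let $k=k_{\alpha j}$ be free and $D=k-q$. Let
$E\ne0$ be an integer vector orthogonal to $D$. It satisfies the conditions of
(a), because $D$ has two nonzero components and $\langle D,D^*\rangle\neq0$.
Adjoin
\[
p_{\alpha j}=q+tE,\qquad k_{\alpha,j+1}=k+tE
\]
and their mirror images, with $|W(p_{\alpha j})-v_j|<\zeta$. This creates the
required rectangle and its mirror image. For a right angle as in (a) there are
three cases.

If $C_1=B_1$, then three distinct points share the same $Z_1$. This value must
be $0$, and the right angle is an old one.

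If $\{B_1,C_1\}=\{E,E^*\}$, then $A_0-B_0$ is $\pm D$ or $\pm D^*$. By
\eqref{eq:coef} it is orthogonal to $E-E^*$, and so $D$ is parallel to a
coordinate axis. This is excluded.

Otherwise we can assume $\{B_1,C_1\}=\{0,E\}$ by symmetry. The first equation
of \eqref{eq:coef} and the freeness of $k$ give $\{A_0,B_0\}=\{k,q\}$. The
second gives $C_0=B_0$, since otherwise the segment from $q$ to $k$ would be a
side of a rectangle in $S$. Thus $(A,B,C)$ is a corner of the new rectangle.

It remains to check that $k_{\alpha,j+1}$ is free. The polynomial
$\langle D+tE,D^*+tE^*\rangle$ is not zero. Suppose that $A\ne B$ and that
$A-B$ is parallel to $D+tE$ identically in $t$. The coefficient of $t^2$ in the
determinant shows that $A_1-B_1=mE$ with $m\in\{0,\pm1\}$. Then $A_0-B_0-mD$ is
parallel to $D+tE$ for all $t$, and hence vanishes. Since $A\neq B$, we have
$m\ne0$, and we can assume $m=1$. As $k$ is free, $(A_0,B_0)=(k,q)$. Moreover
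$(A_1,B_1)=(E,0)$. So $(A,B)=(k_{\alpha,j+1},q)$, as required.

For each $\alpha$ in turn, we apply (b) once and (c) $J$ times.
\end{proof}

\subsection{Choice of the weights}
For $w\ge3$, the function
\[
\kappa(w,v)=\frac1w+\frac1v-\frac1{w+v-1}
\]
is strictly decreasing in $v\in[1,3]$, with $\kappa(w,1)=1$ and
$\kappa(w,3)<\frac12<\kappa(w,2)$. Given $L\ge3$ and $0\le\eta<\frac12$, we
can thus define $v_j^\eta\in(1,3)$ and $w_j^\eta$ recursively by
\begin{equation}\label{eq:rec}
w_0^\eta=L,\qquad\kappa(w_j^\eta,v_j^\eta)=\tfrac12+\eta,\qquad
w_{j+1}^\eta=w_j^\eta+v_j^\eta-1 .
\end{equation}
These numbers depend continuously on $\eta$. From now on, $w_j$ and $v_j$
denote their values at $\eta=0$. Then $2<v_j<3$ and $w_j\ge L+j$. The equation
for $v_j$ gives $v_j=2+\cO(w_j^{-2})$, and summation gives
$w_j=L+j+\cO(1/L)$ uniformly in $j$. We put
\[
h=1/L,\qquad X_j=1+jh,\qquad\Gamma_j=h^{-1}(w_jw_{j+1}v_j)^{-1/2}.
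\]
Then $\Gamma_j=(2X_jX_{j+1})^{-1/2}+\cO(h^2)$. With
$\Gamma(X)=1/(\sqrt2X)$, this implies
\begin{equation}\label{eq:Gamma}
\Gamma_j=\Gamma(X_j)+\cO(h),\qquad
\frac{\Gamma_j-\Gamma_{j-1}}h=\Gamma'(X_j)+\cO(h).
\end{equation}

\subsection{The chain equations as a finite difference scheme}
As the number $\nu$ of chains tends to infinity, the envelope equations will
reduce to the \emph{chain equations}
\begin{equation}\label{eq:chain}
\begin{aligned}
\iu\,w_j\dot a_j&=2\,c\,\ol{b_j}\,a_{j+1}+2\,\ol c\,b_{j-1}a_{j-1},&&0\le j\le J,\\
\iu\,v_j\dot b_j&=2\,c\,\ol{a_j}\,a_{j+1},&&0\le j<J,\\
\iu\,\dot c&=2\textstyle\sum_{j=0}^{J-1}a_jb_j\ol{a_{j+1}} .
\end{aligned}
\end{equation}
The dot is the derivative with respect to a time $\sigma$, and terms with an
index out of range are omitted.

For $\phi\in\R^{J+1}$ with $\|\phi\|_h^2:=h\sum_j\phi_j^2<2$ and for
$0\le j<J$, let
\[
\beta_j(\phi)=\Bigl(2-h\sum_{i>j}\phi_i^2\Bigr)^{1/2},\qquad
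g_j(\phi)=\Gamma_j\beta_j(\phi),
\]
and let $g_{-1}=g_J=0$. We consider the semi-discrete scheme
\begin{equation}\label{eq:scheme}
\frac{\d\phi}{\d T}=\mathcal S(\phi)\phi,\qquad
\bigl(\mathcal S(\phi)\psi\bigr)_j
=\frac{g_{j-1}(\phi)\psi_{j-1}-g_j(\phi)\psi_{j+1}}h .
\end{equation}
The matrix $\mathcal S(\phi)$ is skew-symmetric. Hence $\|\phi\|_h$ is
conserved and solutions are global.

\begin{lemma}[Solutions of the chain equations]\label{lem:real}
Let $\phi$ solve \eqref{eq:scheme}, and write $\beta_j=\beta_j(\phi)$. Then
\[
a_j=(-\iu)^j\sqrt{h/w_j}\;\phi_j,\qquad b_j=\beta_j/\sqrt{v_j},\qquad
c=\Bigl(2J+1-\sum_{j=0}^{J-1}\beta_j^2\Bigr)^{1/2}
\]
solve \eqref{eq:chain} in the time $\sigma=\int_0^T(2h^2c)^{-1}\,\d T'$.
\end{lemma}

\begin{proof}
Note that $1\le c^2\le2J+1$. By telescoping, the $T$-derivative of
$h\sum_{i>j}\phi_i^2$ is $2g_j\phi_j\phi_{j+1}$, and so
$\d\beta_j/\d T=-\Gamma_j\phi_j\phi_{j+1}$. With
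$\gamma_j=h\Gamma_j=(w_jw_{j+1}v_j)^{-1/2}$ we obtain
\begin{gather*}
\dot\phi_j=2c\,(\gamma_{j-1}\beta_{j-1}\phi_{j-1}-\gamma_j\beta_j\phi_{j+1}),\\
\dot\beta_j=-2c\,h\gamma_j\phi_j\phi_{j+1},\qquad
\dot c=2h\sum_j\gamma_j\beta_j\phi_j\phi_{j+1}.
\end{gather*}
These are the equations \eqref{eq:chain} in the variables $\phi_j,\beta_j,c$.
\end{proof}

\subsection{A rarefaction wave}\label{subsec:rare}
The scheme \eqref{eq:scheme} discretizes the equation
\begin{equation}\label{eq:transport}
\partial_T\Phi+2g\,\partial_X\Phi+(\partial_Xg)\,\Phi=0,\qquad
g=\Gamma\beta,\qquad\beta=\Bigl(2-\int_X^\infty\Phi^2\,\d X'\Bigr)^{1/2}
\end{equation}
on $X\ge1$, which we solve by characteristics. Fix a real
$\Phi_0\in C_c^\infty(2,3)$ with $\int\Phi_0^2=1$. The corresponding function
$\beta(0,\cdot)$ is smooth and nondecreasing, with values in $[1,\sqrt2]$. For
$T\ge0$ and $Z\ge1$ put
\[
X(T,Z)=\bigl(Z^2+2\sqrt2\,\beta(0,Z)\,T\bigr)^{1/2}.
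\]
Then $\partial_ZX>0$, so the characteristics never cross. We define
\begin{equation}\label{eq:Phi}
\Phi\bigl(T,X(T,Z)\bigr)=\Phi_0(Z)\,\bigl(\partial_ZX(T,Z)\bigr)^{-1/2},
\end{equation}
and $\Phi=0$ to the left of $X(T,1)$. This function is smooth. A change of
variables shows that $\beta(T,X(T,Z))=\beta(0,Z)$, and hence
$\partial_TX=2g(T,X)$. Differentiating \eqref{eq:Phi} with respect to $T$ now
gives \eqref{eq:transport}. Moreover, $\int\Phi^2\,\d X=1$ for all $T$, and for
every integer $Q\ge1$,
\begin{equation}\label{eq:supp}
\operatorname{supp}\Phi(T,\cdot)\subset[2,2Q+3]\quad(0\le T\le Q^2),\qquad
\operatorname{supp}\Phi(Q^2,\cdot)\subset[Q,2Q+3].
\end{equation}

\section{Main results}\label{sec:main}

\subsection{Growth in the envelope equations}
In view of \eqref{eq:k}, the squared Sobolev norm corresponds to
\[
\cN_s(z)=\sum_{n\in\Lambda}w(n)^{2s}|z_n|^2 .
\]

\begin{theorem}[Growth of the envelopes]\label{thm:env}
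For every $s>1$ and $G>0$ there are an admissible set $\Lambda$, a solution $z$
of \eqref{eq:env} and a time $\tau_*>0$ such that
\[
\cN_s(z(\tau_*))>G\,\cN_s(z(0))>0 .
\]
\end{theorem}

\subsection{Growth in the Klein--Gordon equation}
Together with Proposition~\ref{prop:approx}, this yields the principal result.

\begin{theorem}[Growth of Sobolev norms]\label{thm:main}
Let $d\ge3$ and $\lambda\ne0$, and let $\mu^2>0$ be a sum of $d$ squares of
rational numbers. For every $s>1$ and all $\delta,K>0$ there are a time $t_*>0$
and a smooth real solution $u$ of \eqref{eq:KG} on $[0,t_*]\times\T^d$ such that
\[
\|u(0)\|_s<\delta\qquad\text{and}\qquad\|u(t_*,\cdot)\|_{H^s}>K .
\]
\end{theorem}

\begin{remark}[Range of the parameters]
Every rational $\mu>0$ is allowed. By the theorems of Lagrange and Legendre on
sums of squares, the theorem covers every positive rational $\mu^2$ if $d\ge4$,
and every positive integer $\mu^2$ not of the form $4^i(8l+7)$ if $d=3$. For
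$d=3$, energy conservation shows that the statement is false at $s=1$.
\end{remark}

\begin{corollary}[Generic masses]\label{cor}
Let $d\ge3$ and $\lambda\ne0$. There is a dense $G_\delta$ set of masses
$\mu\in(0,\infty)$ for which the conclusion of Theorem~\ref{thm:main} holds for
all $s>1$ and all $\delta,K>0$.
\end{corollary}

The parameters in the proofs are chosen in the order $Q$, $L$, $\nu$, $N$, each
large in terms of the previous ones.

\section{Consistency}\label{sec:cons}

\subsection{Defect of the rarefaction wave in the difference scheme}
\label{subsec:cons1}
Fix an integer $Q\ge1$. For an integer $L\ge3$ let $J=(2Q+3)L$, so that
$X_J=2Q+4$. Here and in Section~\ref{subsec:stab1}, constants may depend on $Q$
but not on $h=1/L$. We sample the rarefaction wave,
\[
\wt\phi_j(T)=\Phi(T,X_j),\qquad0\le j\le J,\quad0\le T\le Q^2 .
\]
By \eqref{eq:supp}, $\wt\phi_j=0$ for $j\in\{0,1,J-1,J\}$, and
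$\|\wt\phi\|_h^2=1+\cO(h)$. We take $h$ so small that
$\|\wt\phi\|_h^2\le\frac32$.

\begin{lemma}[Defect bound for the difference scheme]\label{lem:cons1}
The defect $\cR=\d\wt\phi/\d T-\mathcal S(\wt\phi)\wt\phi$ satisfies
$\|\cR(T)\|_h\le Ch$ for $0\le T\le Q^2$.
\end{lemma}

\begin{proof}
The components $j=0$ and $j=J$ vanish. For $0<j<J$ we have
$\beta_j(\phi)^2-\beta_{j-1}(\phi)^2=h\phi_j^2$. Omitting the argument $\phi$ of
$\beta_j$, we can therefore write
\begin{equation}\label{eq:S}
\bigl(\mathcal S(\phi)\psi\bigr)_j
=-\Gamma_j\beta_j\,\frac{\psi_{j+1}-\psi_{j-1}}h
-\Bigl(\frac{\Gamma_j-\Gamma_{j-1}}h\,\beta_j
+\frac{\Gamma_{j-1}\,\phi_j^2}{\beta_j+\beta_{j-1}}\Bigr)\psi_{j-1}.
\end{equation}
Take $\phi=\psi=\wt\phi$. Comparison of the Riemann sum with the integral gives
$\beta_j=\beta(T,X_j)+\cO(h)$. By \eqref{eq:Gamma} and
$\partial_X\beta=\Phi^2/(2\beta)$, the large bracket equals
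$\partial_Xg(T,X_j)+\cO(h)$. The first term equals $-2g\,\partial_X\Phi+\cO(h)$
at $(T,X_j)$. Equation \eqref{eq:transport} now gives $\cR_j=\cO(h)$.
\end{proof}

\subsection{Defect of the envelopes in the chain equations}\label{subsec:cons2}
We now fix $L\ge3$, $J\ge1$ and a solution $(a_j,b_j,c)$ of \eqref{eq:chain} on
$[0,\sigma_*]$. Here and in Section~\ref{subsec:stab2}, constants may depend on
these data but not on $\nu$ or $\alpha$. For large $\nu$ let
\[
\eta=\frac{Y_0}{4\nu},\qquad
Y_0=|c(0)|^2+2\sum_j|a_j(0)|^2+2\sum_j|b_j(0)|^2 .
\]
We apply Lemma~\ref{lem:set} with the numbers $L$ and $v_j^\eta$. By
\eqref{eq:pyth} and \eqref{eq:rec}, we can choose $\zeta=\zeta(\nu)$ so small
that
\begin{equation}\label{eq:Wlim}
W(r)\le1/\nu,\qquad W(k_{\alpha j})\to w_j,\qquad W(p_{\alpha j})\to v_j
\qquad(\nu\to\infty)
\end{equation}
uniformly in $\alpha$, and
\begin{equation}\label{eq:tune}
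\kappa_{\alpha j}:=\frac1{W(k_{\alpha j})}+\frac1{W(p_{\alpha j})}
-\frac1{W(k_{\alpha,j+1})}=\frac12+\frac{Y_0}{4\nu}+\cO(\nu^{-2}).
\end{equation}
We replace $w(n)$ by $W(n)$ in \eqref{eq:env}, which only rescales $\tau$. A
prime denotes the derivative with respect to this rescaled $\tau$.

Attach the sign $-1$ to $q$, to the $p_{\alpha j}$ and to their mirror images,
and the sign $+1$ to the other points. The product of the signs over each
rectangle is $+1$. Reflection followed by multiplication with these signs is
thus a symmetry of \eqref{eq:env}, and the relations
\[
z_{r^*}=z_r,\qquad z_{q^*}=-z_q,\qquad
z_{k_{\alpha j}^*}=z_{k_{\alpha j}},\qquad
z_{p_{\alpha j}^*}=-z_{p_{\alpha j}}
\]
are preserved. Let $z$ be the solution that satisfies them and has the initial
values
\[
z_r=\nu^{1/2},\qquad z_q=c(0),\qquad z_{k_{\alpha j}}=\nu^{-1/2}a_j(0),\qquad
z_{p_{\alpha j}}=\nu^{-1/2}b_j(0).
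\]
The equation for $z_r$ is $\iu W(r)z_r'=(2M-|z_r|^2-2|z_q|^2)z_r$. Hence
$|z_r|^2=\nu$ for all times. With the index $\alpha$ suppressed, the other
equations are
\begin{equation}\label{eq:sym}
\begin{aligned}
\iu W(k_j)z_{k_j}'&=(2M-|z_{k_j}|^2)z_{k_j}
+2z_q\ol{z_{p_j}}z_{k_{j+1}}+2\ol{z_q}z_{p_{j-1}}z_{k_{j-1}},\\
\iu W(p_j)z_{p_j}'&=(2M-|z_{p_j}|^2)z_{p_j}+2z_q\ol{z_{k_j}}z_{k_{j+1}},\\
\iu z_q'&=(2M-|z_q|^2-2\nu)z_q
+2\textstyle\sum_{\alpha,j}z_{k_j}z_{p_j}\ol{z_{k_{j+1}}}.
\end{aligned}
\end{equation}
The term $-2\nu z_q=2z_r\ol{z_{r^*}}z_{q^*}$ is the effect of the standing wave.
We have
\begin{equation}\label{eq:M}
M=2(\nu+|z_q|^2+P),\qquad
P=\sum_{\alpha,j}|z_{k_{\alpha j}}|^2+\sum_{\alpha,j}|z_{p_{\alpha j}}|^2 .
\end{equation}
The large diagonal terms in \eqref{eq:sym} are removed by exponential weights.
Let $\theta'=2M$ and $\psi'=|z_q|^2+2\nu$ with $\theta(0)=\psi(0)=0$, and define
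functions of $\sigma=\nu^{-1/2}\tau$ by
\[
z_{k_{\alpha j}}=\nu^{-1/2}\e^{-\iu\theta/W(k_{\alpha j})}\,\wt a_{\alpha j},
\qquad
z_{p_{\alpha j}}=\nu^{-1/2}\e^{-\iu\theta/W(p_{\alpha j})}\,\wt b_{\alpha j},
\qquad
z_q=\e^{-\iu\theta+\iu\psi}\,\wt c .
\]

\begin{lemma}[Defect bound for the envelopes]\label{lem:cons2}
Suppose that all $\wt a_{\alpha j}$, $\wt b_{\alpha j}$ and $\wt c$ are bounded
by a constant $C_0$ on $[0,\sigma_1]$, where $\sigma_1\le\sigma_*$. On this
interval we then have
\begin{align*}
\iu W(k_{\alpha j})\,\frac{\d\wt a_{\alpha j}}{\d\sigma}
&=2\,\wt c\;\ol{\wt b_{\alpha j}}\,\wt a_{\alpha,j+1}
+2\,\ol{\wt c}\;\wt b_{\alpha,j-1}\wt a_{\alpha,j-1}+\cO(\nu^{-1/2}),\\
\iu W(p_{\alpha j})\,\frac{\d\wt b_{\alpha j}}{\d\sigma}
&=2\,\wt c\;\ol{\wt a_{\alpha j}}\,\wt a_{\alpha,j+1}+\cO(\nu^{-1/2}),\\
\iu\,\frac{\d\wt c}{\d\sigma}
&=\frac2\nu\sum_{\alpha,j}\wt a_{\alpha j}\wt b_{\alpha j}\ol{\wt a_{\alpha,j+1}}
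+\cO(\nu^{-1/2}),
\end{align*}
with constants that depend on $C_0$ but not on $\sigma_1$.
\end{lemma}

\begin{proof}
(a) \emph{Transformed equations.} We insert the weighted variables into
\eqref{eq:sym}. The terms $|z_{k_j}|^2z_{k_j}$ and $|z_{p_j}|^2z_{p_j}$
contribute $\cO(\nu^{-1/2})$. Apart from these we obtain the stated equations,
except that each term belonging to the rectangle $(\alpha,j)$ carries a factor
$\e^{\pm\iu\chi_{\alpha j}}$, where
\[
\chi_{\alpha j}=(\kappa_{\alpha j}-1)\theta+\psi .
\]
It remains to show that $\chi_{\alpha j}=\cO(\nu^{-1/2})$. By \eqref{eq:M},
\begin{equation}\label{eq:chi}
\chi_{\alpha j}'=2M\bigl(\kappa_{\alpha j}-\tfrac12\bigr)-Y,\qquad
Y=|z_q|^2+2P,\qquad Y(0)=Y_0 .
\end{equation}

(b) \emph{An almost-invariant.} Let
$F_{\alpha j}=4\operatorname{Im}\bigl(z_{k_{\alpha j}}z_{p_{\alpha j}}
\ol{z_{k_{\alpha,j+1}}}\,\ol{z_q}\bigr)$ for $0\le j<J$, and
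$F_{\alpha,-1}=F_{\alpha J}=0$. From \eqref{eq:sym} we get
\[
(|z_q|^2)'=\sum_{\alpha,j}F_{\alpha j},\qquad
(|z_{p_{\alpha j}}|^2)'=-\frac{F_{\alpha j}}{W(p_{\alpha j})},\qquad
(|z_{k_{\alpha j}}|^2)'=\frac{F_{\alpha,j-1}-F_{\alpha j}}{W(k_{\alpha j})},
\]
and therefore
\[
Y'=\sum_{\alpha,j}(1-2\kappa_{\alpha j})F_{\alpha j}.
\]
This sum has $\nu J$ terms, with $F_{\alpha j}=\cO(\nu^{-3/2})$ by assumption and
$1-2\kappa_{\alpha j}=\cO(\nu^{-1})$ by \eqref{eq:tune}. So
$Y'=\cO(\nu^{-3/2})$. Since $\tau\le\nu^{1/2}\sigma_*$, it follows that
$Y=Y_0+\cO(\nu^{-1})$.

(c) \emph{Bound for the phases.} We have $2M=4\nu+\cO(1)$ by \eqref{eq:M}, and
\eqref{eq:tune} gives $2M(\kappa_{\alpha j}-\frac12)=Y_0+\cO(\nu^{-1})$. With
(b) and \eqref{eq:chi} we obtain $\chi_{\alpha j}'=\cO(\nu^{-1})$. Integration
over $\tau\le\nu^{1/2}\sigma_*$ yields $\chi_{\alpha j}=\cO(\nu^{-1/2})$.
\end{proof}

\section{Stability}\label{sec:stab}

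\subsection{Stability of the difference scheme}\label{subsec:stab1}
The next proof is a consistency and stability argument for smooth solutions in
the manner of Strang \cite{Str}.

\begin{lemma}[Error of the difference scheme]\label{lem:stab1}
In the situation of Section~\ref{subsec:cons1}, let $\phi$ solve
\eqref{eq:scheme} with $\phi(0)=\wt\phi(0)$. For sufficiently small $h$,
\[
\|\phi(T)-\wt\phi(T)\|_h\le Ch,\qquad0\le T\le Q^2 .
\]
\end{lemma}

\begin{proof}
The error $e=\phi-\wt\phi$ satisfies
\[
\frac{\d e}{\d T}=\mathcal S(\phi)e
+\bigl(\mathcal S(\phi)-\mathcal S(\wt\phi)\bigr)\wt\phi-\cR,\qquad e(0)=0 .
\]
Both $\|\phi\|_h^2$ and $\|\wt\phi\|_h^2$ are at most $\frac32$. Hence all
$\beta_j(\phi)$ and $\beta_j(\wt\phi)$ lie in $[1/\sqrt2,\sqrt2]$, and the
Cauchy--Schwarz inequality gives
$|\beta_j(\phi)-\beta_j(\wt\phi)|\le C\|e\|_h$. The values and the difference
quotients of $\wt\phi_j$ and $\Gamma_j$ are bounded. As long as
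$\max_j|e_j|\le1$, formula \eqref{eq:S} with $\psi=\wt\phi$ thus shows that
\[
\bigl|\bigl((\mathcal S(\phi)-\mathcal S(\wt\phi))\wt\phi\bigr)_j\bigr|
\le C\bigl(\|e\|_h+|e_j|\bigr).
\]
For $j=0$ and $j=J$ the left-hand side vanishes. We take the inner product of
the error equation with $e$, and use the skew-symmetry of $\mathcal S(\phi)$ and
Lemma~\ref{lem:cons1}. This gives
\[
\frac{\d}{\d T}\|e\|_h^2\le C\bigl(\|e\|_h^2+h^2\bigr),
\]
and hence $\|e\|_h\le Ch$. Then
$\max_j|e_j|\le h^{-1/2}\|e\|_h\le Ch^{1/2}<1$ for small $h$, so the estimate
extends up to $T=Q^2$.
\end{proof}

\subsection{Stability of the chain equations}\label{subsec:stab2}
For a solution of \eqref{eq:chain} we put
\[
H_s(\sigma)=|c(\sigma)|^2+\sum_jw_j^{2s}|a_j(\sigma)|^2
+\sum_jv_j^{2s}|b_j(\sigma)|^2 .
\]

\begin{lemma}[Limit of many chains]\label{lem:stab2}
In the situation of Section~\ref{subsec:cons2}, for $s>1$ and
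$0\le\sigma\le\sigma_*$,
\[
\sum_{n\in\Lambda}W(n)^{2s}\,|z_n(\nu^{1/2}\sigma)|^2\to2H_s(\sigma)
\qquad\text{as }\nu\to\infty .
\]
\end{lemma}

\begin{proof}
Let $e(\sigma)$ be the maximum of all $|\wt a_{\alpha j}-a_j|$,
$|\wt b_{\alpha j}-b_j|$ and $|\wt c-c|$. Then $e(0)=0$. As long as $e\le1$,
Lemma~\ref{lem:cons2} applies. We subtract \eqref{eq:chain} from its equations.
The sum over $\alpha$ enters only as an average, so the right-hand sides are
Lipschitz continuous in the maximum norm, uniformly in $\nu$. With
\eqref{eq:Wlim} we obtain
\[
e(\sigma)\le C\int_0^\sigma e(\sigma')\,\d\sigma'+o(1)\qquad(\nu\to\infty).
\]
By Gronwall's inequality, $e<1$ on all of $[0,\sigma_*]$ for large $\nu$, and
$e\to0$ uniformly. The points $r$ and $r^*$ contribute at most $2\nu^{1-2s}$ to
the sum, which tends to zero. The other points contribute $2H_s(\sigma)+o(1)$.
\end{proof}

We can now prove the results of Section~\ref{sec:main}.

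\begin{proof}[Proof of Theorem~\ref{thm:env}]
Choose an integer $Q$ with $(Q/4)^{2s-1}>6G$. For a large integer $L$, let
$\phi$ be the solution in Lemma~\ref{lem:stab1}. Let $(a_j,b_j,c)$ be the
solution of \eqref{eq:chain} given by Lemma~\ref{lem:real}, and let $\sigma_*$
correspond to $T=Q^2$. Then
\[
H_s=c^2+h\sum_jw_j^{2s-1}\phi_j^2+\sum_jv_j^{2s-1}\beta_j^2 .
\]
The first and third terms together are at most $C_1L$, with $C_1$ depending only
on $Q$ and $s$. Initially $\phi_j$ vanishes unless $X_j\le3$, and in that case
$w_j\le4L$ for large $L$. Since $2s-1>1$, we obtain for large $L$
\[
1\le H_s(0)\le C_1L+\tfrac32(4L)^{2s-1}\le3\,(4L)^{2s-1}.
\]
On the other hand, \eqref{eq:supp} and Lemma~\ref{lem:stab1} show that
$h\sum_{X_j\ge Q}\phi_j(Q^2)^2=1+\cO(h)$. As $w_j\ge LX_j$, we obtain for large $L$
\[
H_s(\sigma_*)\ge\tfrac12(QL)^{2s-1}>G\,H_s(0).
\]
We fix such an $L$ and take $\nu$ large in Lemma~\ref{lem:stab2}. The sum in that
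lemma is $w(q)^{-2s}\cN_s(z)$. Undoing the rescaling of $\tau$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assumption on $\mu$ is \eqref{eq:mass}. Take $\Lambda$, $z$ and $\tau_*$ from
Theorem~\ref{thm:env} with $G=4K^2/\delta^2$, and write $\cN^0=\cN_s(z(0))$ and
$\cN^*=\cN_s(z(\tau_*))$. If $\lambda<0$, replace $z(\tau)$ by $\ol{z(-\tau)}$,
which also solves \eqref{eq:env}. We put
\[
\eps=\delta\,N^{-s}(8\cN^0)^{-1/2},\qquad
t_*=\frac{2N\tau_*}{3|\lambda|\eps^2},
\]
and let $N\to\infty$ with $\Lambda$ and $z$ fixed. Then $\eps\to0$, and
Proposition~\ref{prop:approx} together with \eqref{eq:coord} gives a smooth real
solution $u$ of \eqref{eq:KG} on $[0,t_*]$.

The modes $\pm(n,w(n))$, $n\in\Lambda$, are all distinct, and by \eqref{eq:k}
their wave vectors have length $Nw(n)(1+o(1))$. At $t=0$ only boundedly many
further modes occur, and their wave vectors have length $\cO(N)$. Using
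$\partial_tu=\eps(\partial_t-N\partial_\xi)U$ and the description of the initial
data in Proposition~\ref{prop:approx}, we find
\[
\|u(0)\|_s^2=\eps^2N^{2s}\bigl(4\cN^0+o(1)\bigr)=\tfrac12\delta^2+o(1).
\]
At $t=t_*$, each Fourier coefficient of $U-V$ is $o(1)$. Keeping only the modes
$\pm(n,w(n))$, we get
\[
\|u(t_*,\cdot)\|_{H^s}^2\ge\eps^2N^{2s}\bigl(2\cN^*+o(1)\bigr)
=\frac{\delta^2\cN^*}{4\cN^0}+o(1).
\]
Since $\delta^2\cN^*/(4\cN^0)>K^2$, both assertions hold for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For an integer $m\ge2$, consider the pairs $(\mu,s)$ for which the conclusion of
Theorem~\ref{thm:main} holds with $\delta=1/m$ and $K=m$. They form an open set,
because smooth solutions depend continuously on $\mu$ and their norms depend
continuously on $s$. Let $\mathcal M_m$ be the set of $\mu>0$ such that
$(\mu,s)$ is such a pair for every $s\in[1+1/m,m]$. This set is open by
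compactness of the interval, and it contains the positive rationals by
Theorem~\ref{thm:main}. The set $\bigcap_m\mathcal M_m$ has the required
properties.
\end{proof}

\end{document}
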